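\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A global Schl\"afli inequality]{A global Schl\"afli inequality --
Milnor's continuity conjecture for all convex hyperbolic polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Milnor conjectured, and Luo proved, that the volume of a hyperbolic simplex
extends continuously to the closure of the space of dihedral angles. Luo and
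Rivin asked what happens for general convex polytopes. We settle the
hyperbolic question for every combinatorial type in every dimension, with the
optimal modulus of continuity: volume is a Lipschitz function of the dihedral
angles in dimensions $n\ge4$, and has modulus $\delta\log(1/\delta)$ in
dimension $3$. We also show that volume depends in a Lipschitz way on the
polar metric, with a bound that involves only the dimension and the total mean
curvature, and that compares polytopes of different combinatorial types. The
proofs rest on a sharp lower bound for volume in terms of scalar curvature,
which may be useful elsewhere.
\end{abstract}

\maketitle

\section{Introduction}

Fix a combinatorial type of convex polytope of dimension $n\ge3$. Each
realization in $\HH^n$ has a dihedral angle $\theta_F$ at every \emph{ridge}
(face of codimension $2$) $F$, and these lists of angles form a bounded subset
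$\Omega$ of a Euclidean space. For simplices the volume is a function on
$\Omega$, and J.~Milnor \cite{Mil} conjectured that it extends continuously to
$\overline\Omega$. F.~Luo \cite{Luo} proved this, and raised the question for
other convex polyhedra.

I.~Rivin \cite{Riv1,Riv2} approached general polytopes through the Schl\"afli
formula
\begin{equation}\label{schlafli}
d\Vol=-\frac1{n-1}\sum_F\Vol_{n-2}(F)\,d\theta_F .
\end{equation}
This controls volume along paths of polytopes. It does not compare two
polytopes which have nearly equal angles but are not joined by a short path,
and for $n\geq4$ realization spaces can be disconnected and very singular
\cite{RG}. Indeed, as Rivin points out, it was not known whether the angles
determine the volume at all. They do for simple polytopes, by the work of
Rivin and Hodgson \cite{RH}. They also do for compact polyhedra in $\HH^3$, by
the recent solution of Stoker's problem there by Li and Xiang \cite{LX}, which
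builds on the infinitesimal theorem of \cite{MM}.

In this paper we compare two polytopes directly, without deforming one into
the other. A \emph{polytope} is the convex hull, with nonempty interior, of
finitely many points of $\HH^n$ and its sphere at infinity. Put
\[
\omega_n(\delta)=\delta\quad(n\ge4),\qquad
\omega_3(\delta)=\delta\log(2+1/\delta).
\]
Our main result on dihedral angles is the following.

\begin{theorem}\label{main}
Let $P$ and $Q$ be combinatorially equivalent polytopes in $\HH^n$, $n\ge3$,
with $m$ facets. If $\delta>0$ and $\theta_F(P)\le\theta_F(Q)+\delta$ for every
ridge $F$, then
\[
\Vol Q-\Vol P\le C(n,m)\,\omega_n(\delta).
\]
\end{theorem}

\begin{corollary}
For every combinatorial type, volume is a function on $\Omega$, and it extends
to $\overline\Omega$ with modulus of continuity $C(n,m)\,\omega_n$. This
modulus is optimal already for simplices.
\end{corollary}

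\begin{proof}
For the first statement, apply Theorem \ref{main} in both directions. By
\eqref{schlafli}, no modulus $o(\delta)$ is possible. The ideal tetrahedron
with angles $\delta,(\pi-\delta)/2,(\pi-\delta)/2$ has volume asymptotic to
$\delta\log(1/\delta)$, so the logarithm is needed when $n=3$.
\end{proof}

In particular, the $C^{0,1}$ regularity stated in \cite{Riv1} holds for all
hyperbolic polytopes when $n\ge4$, but must be weakened by a logarithm when
$n=3$.

If angles are compared multiplicatively, the combinatorics disappears from the
estimate. For a compact polytope $Q$, let $\beta_F=\pi-\theta_F$ be the
exterior angles, let
\[
M(Q)=\sum_F\beta_F(Q)\Vol_{n-2}(F)
\]
be the total mean curvature, and let $Q^*$ be the polar dual with its
piecewise spherical metric (see Section \ref{polar}).

\begin{theorem}\label{global}
Let $P,Q\subset\HH^n$ be compact polytopes, and let $\delta\ge0$. Assume one of
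the following:
\begin{enumerate}
\item There is a $(1+\delta)$-Lipschitz map $P^*\to Q^*$ of degree $\pm1$.
\item $P$ and $Q$ are combinatorially equivalent, and
$\beta_F(Q)\le(1+\delta)\beta_F(P)$ for every ridge $F$.
\end{enumerate}
Then $\Vol Q-\Vol P\le C_n\,\delta\,M(Q)$.
\end{theorem}

Here and below $C_n$ denotes a constant depending only on $n$. Up to that
constant, this is what \eqref{schlafli} predicts to first order in $\delta$.
We do not address whether the angles determine the polytope itself when
$n\ge4$, and we do not treat spherical polytopes or cone manifolds.

The paper is organized as follows. In Section \ref{polar} we state a comparison
theorem (Theorem \ref{master}) and deduce the first case of Theorem
\ref{global}. In Section \ref{angles} we deduce the second case, and Theorem
\ref{main}. Sections \ref{visual} and \ref{scalar} contain the proof of the
comparison theorem. It uses only the scalar and mean curvature of the competing
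domain, and its simplest form is this. We write $\|\cdot\|_1$ for the sum of
the singular values of a linear map, and $H$ for the sum of the principal
curvatures of a boundary (positive for a round ball).

\begin{theorem}\label{fillin}
Let $X$ be a Riemannian manifold diffeomorphic to the closed $n$-ball, with
$\Scal\ge-n(n-1)$, and let $Q\subset\HH^n$ be a compact polytope. If
$\delta>0$ and there is a Lipschitz map $N:\partial X\to Q^*$ of degree $\pm1$
with $\|dN\|_1\le(1+\delta)H$, then $\Vol Q\le\Vol X+C_n\,\delta\,M(Q)$.
\end{theorem}

The link between dihedral angles and scalar curvature is due to Gromov
\cite{Gro}. The boundary value problem for the Dirac operator that we use comes
from Lott \cite{Lott}, Wang--Xie--Yu \cite{WXY} and Brendle \cite{Bre}, and
Wang and Xie \cite{WX} applied it to the Euclidean Stoker problem. Smoothing
corners at the cost of a small boundary error follows \cite{Gro,Bre,Bi}.
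Adding a potential to the Dirac operator, and localizing at its zeros, are
ideas found in \cite{CZ,Wit}, and bounding volume through a map with small
Jacobian is the strategy of \cite{BCG}. The new ingredients are a potential
obtained by minimizing $\int\|df\|_1$, and a convex hypersurface of Minkowski
space, built from $Q$ by mean curvature flow, which serves as the target
of~$f$.

\section{A short proof for polar metrics}\label{polar}

We use the hyperboloid model $\HH^n\subset\RR^{n,1}=\RR\times\RR^n$. The Klein
coordinate of $(x_0,x)$ is $x/x_0$. The \emph{polar dual} $Q^*$ of a compact
polytope $Q$ is the set of outward unit normals of its supporting hyperplanes.
If $h_Q$ is the support function of $Q$ in Klein coordinates, then $Q^*$
consists of the unit vectors of the form $(h_Q(\xi),\xi)$.

The normals along a proper face $F$ form a convex spherical polytope $F_Q^*$,
contained in an open hemisphere. These cells make $Q^*$ a piecewise spherical
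$(n-1)$-sphere, whose edges have lengths $\beta_F$. We give it the length
metric. If $N$ is a Lipschitz map into $Q^*$, then almost everywhere $dN$ is
tangent to a cell, and the Lorentz length $|dN(v)|$ is the metric derivative
of $N$ along $v$. This defines $\|dN\|_1$.

Fix a maximal $1$-separated set $\{y_k\}\subset\HH^n$, with Voronoi cells
$\mathcal V_k\subset \overline B(y_k,1)$, and put $Q_k=Q\cap\mathcal V_k$. Fix
an invariant measure $\mu$ on the space of $2$-planes in $\HH^n$, and write
$\mu(K)$ for the measure of the set of planes meeting $K$. Define
\[
\Lambda_Q(\delta)=\sum_k\min\bigl(\Vol Q_k,\ \delta\,\mu(Q_k)\bigr).
\]

For a bounded function $w\ge0$ on the boundary of a compact manifold $X$, let
$[w]$ be the best constant in the inequality
\[
\int_{\partial X}w\,u^2\le[w]\int_X\bigl(|\nabla u|^2+u^2\bigr).
\]
This is monotone and subadditive in $w$. By the Sobolev trace theorem
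$[w]\le C(X)\|w\|_{L^{n-1}}$, so $[w_j]\to0$ whenever $w_j\to0$ boundedly
almost everywhere.

All our results follow from the next theorem, which is proved at the end of
Section \ref{scalar}.

\begin{theorem}\label{master}
Let $X$ be a Riemannian $n$-ball with $\Scal\ge-n(n-1)$, let $Q$ be a compact
polytope, and let $N:\partial X\to Q^*$ be Lipschitz of degree $\pm1$. Suppose
that
\[
\|dN\|_1\le(1+\delta)(H+w)\quad\text{a.e.},
\]
where $\delta>0$ and $[w]<\eta\le1$. Then
\[
\Vol Q\le(1+\eta)^{n/2}\Vol X+C_n\Lambda_Q(\delta).
\]
\end{theorem}

\begin{remark}\label{c11}
The theorem also holds when $X\subset\HH^n$ is a convex body with $C^{1,1}$
boundary. Indeed, mollifying the radial function of $X$ gives smooth balls
$X_j$, identified radially with $X$ by maps whose bi-Lipschitz constants tend
to $1$, and whose mean curvatures tend to $H$ boundedly almost everywhere. The
hypotheses then hold on $X_j$ with $w+w_j$ in place of $w$, where $[w_j]\to0$.
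\end{remark}

\begin{lemma}\label{loss}
\textup{(a)} $\Lambda_Q(c\delta)\le c\Lambda_Q(\delta)$ for $c\ge1$, and
$\Vol Q\le C_n\Lambda_Q(1)$.

\textup{(b)} $\Lambda_Q(\delta)\le C_n\,\delta\,M(Q)$.

\textup{(c)} If $Q$ has $m$ facets, then
$\Lambda_Q(\delta)\le C(n,m)\,\omega_n(\delta)$.
\end{lemma}

\begin{proof}
We use the Crofton formulas \cite{San}. For a compact polytope $K$, the
$\mu$-integrals of the area, the perimeter, and the sum of the exterior angles
of its plane sections are constant multiples of $\Vol K$,
$\Vol_{n-1}(\partial K)$ and $M(K)$, respectively.

(a) The first claim is clear. Sections of $Q_k$ have bounded area, so
$\Vol Q_k\le C_n\mu(Q_k)$, which gives the second.

(b) Suppose that a plane meets $Q$ in a polygon $D$. The number of pieces $Q_k$
that it meets is at most a constant times the area of the unit neighborhood of
$D$ in the plane, hence at most $C_n(1+\operatorname{perimeter}D)$. The
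exterior angles of $D$ sum to at least $2\pi$. Integrating, we get
\[
\sum_k\mu(Q_k)\le C_n\bigl(M(Q)+\Vol_{n-1}(\partial Q)\bigr).
\]
It remains to recall why $(n-2)\Vol_{n-1}(\partial Q)\le M(Q)$ (compare
\cite{GS}). The restriction of a Busemann function to a facet has Laplacian at
least $n-2$. Apply the divergence theorem on each facet, and note that the sum
of the two unit conormals at a ridge $F$ has length
$2\sin(\beta_F/2)\le\beta_F$.

(c) If $n\ge4$, each ridge is a union of boundedly many simplices of dimension
at least $2$, and these have bounded volume. So $M(Q)\le C(n,m)$, and (b)
applies.

Let $n=3$. Then $Q$ is covered by $O(m)$ ideal tetrahedra. Let $\Delta$ be one
of them, suppose that $\Vol(\Delta\cap\mathcal V_k)\ge\tau$, and pick
$y\in\Delta\cap\mathcal V_k$. In Klein coordinates centered at $y$, the
Euclidean volume of $\Delta$ is at least $c\tau$, and hence so is the Euclidean
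length of each edge (with another $c$). Therefore $y$ is within $\log(C/\tau)$
of all six edges. Since hyperbolic triangles are thin, $y$ is also within a
bounded distance of some edge. The points of one side of an ideal triangle
that are within $R$ of both other sides form an interval of length at most
$2R+C$. So there are at most $C\log(2+1/\tau)$ such indices $k$. Integration
over $0<\tau<\delta$ gives
\[
\sum_k\min\bigl(\Vol(\Delta\cap\mathcal V_k),\delta\bigr)\le C\omega_3(\delta).
\]
Since $\mu(Q_k)$ is bounded, summing over the tetrahedra proves (c).
\end{proof}

Theorem \ref{fillin} follows from Theorem \ref{master} and Lemma
\ref{loss}(b), on letting $\eta\to0$.

Now let $P$ be a compact polytope, and let $P_s$ be its closed
$s$-neighborhood, a convex body with $C^{1,1}$ boundary. Each
$x\in\partial P_s$ can be written as
\[
x=\cosh s\;\pi(x)+\sinh s\;G(x),
\]
where $\pi(x)$ is the nearest point of $P$ and $G(x)\in P^*$. The map $G$ is
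Lipschitz. It has degree $\pm1$, because if $(1,0)$ is interior to $P$, the
$\RR^n$-components of $G(x)$ and $x$ have positive inner product. Over the
interior of a face of codimension $j+1$, the nonzero singular values of $dG$
are $j$ copies of $1/\sinh s$, while $H=j\coth s+(n-1-j)\tanh s$. Hence
\begin{equation}\label{gauss}
\|dG\|_1\le H .
\end{equation}

\begin{proof}[Proof of Theorem \ref{global}, case \textup{(1)}]
We may assume $\delta>0$. Let $q$ be the given map. By \eqref{gauss}, Theorem
\ref{master} applies to $X=P_s$, $N=q\circ G$ and $w=0$. Let $\eta$ and $s$
tend to $0$, and use Lemma \ref{loss}(b).
\end{proof}

\section{Dihedral angles}\label{angles}

The dihedral angles control only the $1$-skeleton of the polar dual. We show
that this is enough, because faces of codimension at least $3$ can be
neglected. First we recall the following result.

\begin{theorem}[Rivin--Hodgson \cite{RH}, Charney--Davis \cite{CD}]
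The polar dual of a compact polytope in $\HH^n$ is a $\mathrm{CAT}(1)$ space.
\end{theorem}

We need two consequences. First, a spherical segment in a cell of $Q^*$ is a
geodesic of $Q^*$. This holds in the interior of a top-dimensional cell, where
the segment is a local geodesic of length less than $\pi$, and in general by
taking limits.

Second, let $c\in Q^*$, and consider a map which moves each point at distance
$r<\pi$ from $c$ along the geodesic to $c$, to distance $\varrho(r)\le r$. By
comparison with the unit sphere, its local Lipschitz constant is at most
\begin{equation}\label{radial}
\max\bigl(|\varrho'(r)|,\ \sin\varrho(r)/\sin r\bigr).
\end{equation}

\begin{lemma}\label{corners}
Let $P,Q$ be combinatorially equivalent compact polytopes, and let $\delta>0$.
Let $q:P^*\to Q^*$ be a Lipschitz map of degree $\pm1$ which is
$(1+\delta)$-Lipschitz on every edge, and which maps every cell $F_P^*$ into
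the $\delta$-neighborhood of $F_Q^*$. Then
\[
\Vol Q\le\Vol P+C_n\Lambda_Q(\delta).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{loss}(a) we may assume that $\epsilon=2^n\delta\le1/2$. Each cell
$F_Q^*$ contains a point $c_F$ at distance less than $\pi/2$ from all of its
points: normalize the point of its convex hull nearest to the origin. For
$0\le\tau\le1$, let $\Gamma_{F,\tau}$ be the contraction toward $c_F$ with
$\varrho(r)=(1-\tau)r$. It preserves $F_Q^*$. On $B(c_F,\pi/2+\epsilon)$ it is
locally $(1+\epsilon)$-Lipschitz by \eqref{radial}, and it is $\pi$-Lipschitz
in $\tau$. In particular, for $\epsilon'\le\epsilon$ it maps the
$\epsilon'$-neighborhood of $F_Q^*$ into the $2\epsilon'$-neighborhood.

\emph{Cutoffs.} For $y\in\partial P$, let $d_k(y)$ be the distance to the
$k$-skeleton of $P$. We choose successively $r_0>r_1>\dots>r_{n-3}>0$, with
$r_0$ as small as we please, and set $r_{n-2}=0$ and
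\[
W_k=\{y\in\partial P:\ d_j(y)\ge r_j^2/2\text{ for all }j<k\}.
\]
For $k\le n-3$ we take $r_k$ so small that the following holds.
\begin{quote}
$(*)$ If $y\in W_k$ is within $2r_k$ of a $k$-face $F$, then every face within
$2r_k$ of $y$ contains $F$.
\end{quote}
This is possible by compactness, since a face not containing $F$ meets $F$ only
in the $(k-1)$-skeleton. The face $F=F_k(y)$ in $(*)$ is unique and locally
constant. Let $\chi_k$ equal $1$ for $d_k\le r_k^2$, equal $0$ for $d_k\ge r_k$,
and be affine in $\log d_k$ in between.

\emph{The boundary map.} Let $X=P_s$ with $s\le r_{n-3}^2$, and write
$y=\pi(x)$. We define $N_k$ on $\pi^{-1}(W_k)$ by downward induction, starting
with $N_{n-2}=q\circ G$:
\[
N_k(x)=\begin{cases}
N_{k+1}(x),& d_k(y)\ge r_k,\\
\Gamma_{F_k(y),\chi_k(y)}\bigl(N_{k+1}(x)\bigr),& r_k^2/2\le d_k(y)\le r_k,\\
c_{F_k(y)},& d_k(y)\le r_k^2.
\end{cases}
\]
We claim that $N_k(x)$ is within $2^{n-2-k}\delta$ of the cell dual to some
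face at distance at most $r_k$ from $y$. This is true for $k=n-2$. If it is
true for $k+1$ and $d_k(y)\le r_k$, then by $(*)$ that face contains $F_k(y)$,
so its cell lies in the cell of $F_k(y)$. Thus the contraction is defined, and
the claim follows for $k$. The three formulas agree on overlaps, so $N=N_0$ is
a Lipschitz map $\partial X\to Q^*$.

Let $N^{(k)}$ be the map obtained by starting the induction with
$N_k=q\circ G$. Replacing this initial map by
$\Gamma_{F_k,\tau\chi_k}\circ q\circ G$, $0\le\tau\le1$, gives a homotopy from
$N^{(k)}$ to $N^{(k+1)}$. Since $N^{(0)}=q\circ G$ and $N^{(n-2)}=N$, the degree
of $N$ is $\pm1$.

\emph{The error.} Near a point with $y$ in the $(n-3)$-skeleton, the formula
for $N$ does not involve $q\circ G$. Almost everywhere else, $d(q\circ G)$ has
rank at most one and norm at most $(1+\delta)H$. The chain rule gives
\[
|dN(v)|\le(1+\epsilon)^n|d(q\circ G)(v)|+C_n\sum_k|d(\chi_k\circ\pi)(v)|,
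\]
where the first term is omitted over the $(n-3)$-skeleton. For any orthonormal
basis $(v_i)$ we have $\|dN\|_1\le\sum|dN(v_i)|$, and we choose a basis adapted
to $d(q\circ G)$. Where $d\chi_k\ne0$, we have
$|d\chi_k|\le1/(d_k|\log r_k|)$ and $\dist(x,F_k(y))\le2d_k(y)$. Therefore
\[
\|dN\|_1\le(1+C_n\delta)H+w,\qquad
w(x)=\frac{C_n}{|\log r_0|}\sum_{\dim F\le n-3}\frac1{\dist(x,F)}.
\]

To estimate $[w]$, use Klein coordinates centered inside $P$. The bodies $P_s$,
$s\le1$, are convex and lie between two fixed balls. Let $\varrho$ be the
Euclidean distance to an $(n-3)$-plane containing $F$. The divergence theorem
for the field $u^2x/\varrho$ gives
\[
\int_{\partial X}\frac{u^2}{\varrho}
\le C\int_X\Bigl(|\nabla u|^2+\frac{u^2}{\varrho^2}\Bigr)
\le C'\int_X\bigl(|\nabla u|^2+u^2\bigr).
\]
The last step is Hardy's inequality in codimension $3$, applied to an extension
of $u$ to $\RR^n$. The constants depend only on $P$. Thus
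$[w]\le C(P)/|\log r_0|$. Apply Theorem \ref{master} and Remark \ref{c11}, and
let $r_0\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}, case \textup{(2)}]
We may assume $\delta>0$. Map each edge of $P^*$ onto the corresponding edge of
$Q^*$ with constant speed. Extend this to a cellular Lipschitz homeomorphism by
coning in each cell, and apply Lemmas \ref{corners} and \ref{loss}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A small homothetic contraction in Klein coordinates makes a polytope compact,
and changes its angles and volume arbitrarily little. So we may assume that $P$
and $Q$ are compact. Since $\Vol Q\le C(n,m)$, we may also assume that
$\delta<1/(8m)$, so that $(1-4\delta)^{-m}\le2$. We know that
$\beta_F(Q)\le\beta_F(P)+\delta$. This says little about ratios of short edges,
so we first collapse a neighborhood of each vertex of $Q^*$.

For $c\in Q^*$, let $\Pi_c$ be the radial map for which $\varrho=0$ on
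$[0,4\delta]$ and $\varrho$ is affine on $[4\delta,1]$, and which is the
identity outside $B(c,1)$. By \eqref{radial} it is
$(1-4\delta)^{-1}$-Lipschitz, and it moves points by at most $4\delta$. Let
$a_1,\dots,a_m$ be the vertices of $Q^*$. Put
$\Pi=\Pi_{c_m}\circ\dots\circ\Pi_{c_1}$, where $c_i$ is the image of $a_i$ under
the first $i-1$ maps. Then $\Pi$ is $(1+8m\delta)$-Lipschitz, moves points by at
most $4m\delta$, is homotopic to the identity, and is constant on each ball
$B(a_i,2\delta)$.

Define a cellular Lipschitz homeomorphism $q_0:P^*\to Q^*$ as follows. On an
edge with $\beta_F(Q)\le2\delta$, it has constant speed. On any other edge
$\beta_F(Q)-2\delta<\beta_F(P)$, and we let $q_0$ be an isometry between
terminal segments of length $\beta_F(Q)-2\delta$, with constant speed on the
rest. Extend by coning. Then $q=\Pi\circ q_0$ satisfies the hypotheses of Lemma
\ref{corners}, with $8m\delta$ in place of $\delta$. Lemma \ref{loss}(a),(c)
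finishes the proof.
\end{proof}

\section{Visual estimates}\label{visual}

By a \emph{convex graph} we mean a hypersurface
$Z=\{(\varphi(x),x)\}\subset\RR^{n,1}$, where $\varphi:\RR^n\to\RR$ is smooth and
convex and $\sup|\nabla\varphi|<1$. This notion does not depend on the
time-oriented Lorentz frame. The induced metric $|dx|^2-d\varphi^2$ is complete.
The future unit normal defines the Gauss map $\gamma:Z\to\HH^n$, which is
$\nabla\varphi$ in Klein coordinates. The second fundamental form is
$\II=D^2\varphi/\sqrt{1-|\nabla\varphi|^2}$, and $\gamma$ has Jacobian
$\det\II$. For orthonormal vectors $e,e'$ the Gauss equation reads
\begin{equation}\label{gausseq}
-\sec(e,e')=\II(e,e)\,\II(e',e')-\II(e,e')^2\ge0.
\end{equation}
Thus $Z$ is a Hadamard manifold, and $-\sec$ is at least the product of the two
smallest eigenvalues of $D^2\varphi$.

Write $\log_z=\exp_z^{-1}$. If $p$ is a map into $Z$ which misses $z$, its
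\emph{visual map} from $z$ is
\[
\nu_z=\log_zp\,/\,|\log_zp|.
\]
We will construct $Z$ so that it resembles the cone over $Q^*$ at infinity,
while from most points $Q^*$ looks smaller by the factor $1+\delta$. Call a
Jacobi field $J$ along a unit speed geodesic \emph{standard} if it is normal to
the geodesic, $J(0)=0$ and $|J'(0)|=1$. Then $|J|''\ge-\sec\cdot|J|\ge0$, and so
$|J(s)|\ge s$.

Recall that a smooth convex body $K\subset\RR^n$ with positive principal
curvatures evolves under Euclidean mean curvature flow through bodies $K_\tau$
of the same kind, until it shrinks to a point \cite{Hui}.

\begin{lemma}\label{local}
Let $K$ be such a body, contained in the ball of radius $\tanh1$, whose flow
exists beyond the time $\tau_0=20\delta$. Then there are a convex graph with
$\nabla\varphi(\RR^n)\subset K$, and radii $r_0<r_1$, such that:
\begin{enumerate}
\item $\nabla\varphi(\{|x|\le r_0\})\supset K_{\tau_0}$.
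\item A geodesic starting over $\{|x|\le r_0\}$ stays over $\{|x|<r_1\}$ up to
time $r_1/3$, and its standard Jacobi fields satisfy $|J|'(r_1/3)\ge1+\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau(y)$ be the time at which the flow passes through $y$. Along a level
set with outer normal $\nn$ and mean curvature $H$, we have
$\nabla\tau=-\nn/H$. So the tangential part of $-D^2\tau$ is positive definite
and has trace $1$. Choose $c$ with $c^{-1}\le|\nabla\tau|\le c$ on the shell
$0\le\tau\le\tau_0$.

For large $\alpha$, let $\Theta=e^{-\alpha\tau}$ on the shell, and
$\Theta=e^{-\alpha\tau_0}$ on $K_{\tau_0}$. On the shell,
\[
D^2\Theta=\alpha e^{-\alpha\tau}\bigl(\alpha\,d\tau\otimes d\tau-D^2\tau\bigr)
\]
is positive definite, so $\Theta$ is convex on $K$. The second elementary
symmetric function of its eigenvalues is
\begin{equation}\label{sigma2}
\sigma_2(D^2\Theta)=\alpha^2e^{-2\alpha\tau}\bigl(\alpha|\nabla\tau|^2+O(1)\bigr)
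<2\alpha|\nabla\Theta|^2.
\end{equation}

Put $\varphi_1(x)=\max_{y\in K}(x\cdot y-\Theta(y))$, and let
$r_0=2c\alpha e^{-\alpha\tau_0}$ and $r_1=\alpha/2c$. Subgradients of $\Theta$ have
norm at most $r_0/2$ on $K_{\tau_0}$, and at least $2r_1$ on $\partial K$. So
for $x$ near the annulus $r_0\le|x|\le r_1$, the maximum is attained only in the
open shell, at the point where $\nabla\Theta=x$. There $\varphi_1$ is smooth and
$D^2\varphi_1=(D^2\Theta)^{-1}$. By \eqref{sigma2}, the product of the two
smallest eigenvalues of $D^2\varphi_1$ exceeds $1/(2\alpha|x|^2)$ on the
annulus. Also $\varphi_1(x)-x\cdot y>\varphi_1(0)$ whenever $|x|=r_0$ and
$y\in K_{\tau_0}$.

Let $\varphi$ be a mollification of $\varphi_1$, so fine that these two strict
inequalities persist. It is convex, with gradient in $K$. For
$y\in K_{\tau_0}$, the function $\varphi(x)-x\cdot y$ has a local minimum in
$\{|x|<r_0\}$. This proves (1).

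The metric of the graph lies between $|dx|^2/\cosh^21$ and $|dx|^2$, and
geodesics are minimizing. So a geodesic as in (2) satisfies
$s-r_0\le|x(s)|\le r_0+s\cosh1$. For $2r_0\le s\le r_1/3$ this gives
$r_0\le|x(s)|<3s\le r_1$, and hence
\[
|J|''\ge\frac{s}{2\alpha(3s)^2}=\frac1{18\alpha s}.
\]
Since $\log(r_1/r_0)=\alpha\tau_0-O(1)$, integration gives
$|J|'(r_1/3)\ge1+\tau_0/20$ for large $\alpha$.
\end{proof}

\begin{lemma}\label{glue}
Let $Q$ be a compact polytope and let $\delta>0$. There are a convex graph $Z$
and a compact set $E\subset Z$ such that:
\begin{enumerate}
\item $\nabla\varphi(\RR^n)\subset Q$, and $\varphi-h_Q$ is bounded.
\item $\Vol\gamma(E)\ge\Vol Q-C_n\Lambda_Q(\delta)$.
\item For some $s_0$, all standard Jacobi fields along geodesics starting in $E$
satisfy $|J(s)|\ge(1+\delta)(s-s_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a piece $Q_k$ with nonempty interior, in Klein coordinates centered at
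$y_k$. Choose a smooth convex body $K^k$ with positive principal curvatures in
the interior of $Q_k$, such that
$\Vol(Q_k\setminus K^k)\le\delta\mu(Q_k)$.

Under mean curvature flow, Euclidean volume decreases at the rate $\int H$. By
the Euclidean Crofton formula, this rate is a constant multiple of the Euclidean
measure of the $2$-planes meeting the body. On $\overline B(y_k,1)$ the Euclidean
and hyperbolic measures are comparable, both for points and for planes. So
$K^k$ loses hyperbolic volume at most $C_n\delta\mu(Q_k)$ by the time
$\tau_0=20\delta$. Discard those $k$ for which the flow does not last beyond
$\tau_0$. The remaining ones satisfy
\begin{equation}\label{kept}
\sum_k\Vol K^k_{\tau_0}\ge\Vol Q-C_n\Lambda_Q(\delta).
\end{equation}

For each remaining $k$, Lemma \ref{local} gives a convex graph $Z_k$ with Gauss
image in $K^k$. Call its part over $\{|x|\le r_1\}$ its \emph{patch}. Translate
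$Z_k$ by the vector $\rho y_k$, with $\rho$ large, and write the result as the
graph of a function $\varphi_k$ in one fixed Lorentz frame.

We claim that $\varphi_k\ge\varphi_l+2$ over the $k$-th patch, for all $l\ne k$.
The future of $Z_l$ is the intersection of the futures of its tangent
hyperplanes. So there is $C$ such that it contains every $p$ with
$-\ip py\ge C$ for all $y\in K^l$. For $p$ in a bounded set and $y\in K^l$,
\[
-\ip{p+\rho y_k-\rho y_l}{y}=\rho\bigl(\cosh d(y,y_k)-\cosh d(y,y_l)\bigr)+O(1).
\]
This tends to $+\infty$ uniformly, since $K^l$ is a compact subset of the
interior of $\mathcal V_l$. The claim follows.

Let $\varphi_\infty$ be a mollification of $h_Q$, lowered by a constant so that
$\varphi_k\ge\varphi_\infty+2$ over the $k$-th patch for every $k$. Let $\varphi$
be the regularized maximum of $\varphi_\infty$ and the $\varphi_k$. (This means
that we convolve the function $\max$ with an even mollifier supported in
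$[-1,1]$ in each variable.) Then $\varphi$ is smooth and convex, and
$\nabla\varphi$ is a convex combination of points of $Q$. Consequently
$\varphi\le h_Q+\varphi(0)$, while $\varphi\ge\varphi_\infty-1$. This proves (1).

Over the $k$-th patch, $\varphi=\varphi_k$. Let $E$ be the union of the parts of
the patches which lay over $\{|x|\le r_0\}$. Then (2) follows from \eqref{kept}
and Lemma \ref{local}(1), and (3) follows from Lemma \ref{local}(2) and the
convexity of $|J|$.
\end{proof}

\begin{theorem}\label{visualthm}
Let $Z$ and $E$ be as in Lemma \ref{glue}, and let $N:\partial X\to Q^*$ be
Lipschitz of degree $\pm1$. There are smooth maps
$p_j:\partial X\to Z\setminus E$ whose visual maps $\nu_{z,j}$, $z\in E$, have
degree $\pm1$ and uniformly bounded derivatives, and satisfy
\[
\limsup_{j\to\infty}\ \sup_{z\in E}\|d\nu_{z,j}\|_1\le\frac{\|dN\|_1}{1+\delta}
\quad\text{a.e.}
\]
\end{theorem}

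\begin{proof}
Write $N=(h_Q(\xi),\xi)$. Choose smooth maps $\xi_j$ such that $\xi_j\to\xi$
uniformly and $d\xi_j\to d\xi$ boundedly almost everywhere. Put
$p_j=(\varphi(j\xi_j),j\xi_j)$. Then $p_j/j\to N$ uniformly. For large $j$, the
map $p_j$ misses $E$ and has winding number $\pm1$ about each point of $E$.
This gives the claim about degrees.

The function $x\cdot\nabla\varphi-\varphi$ is the Legendre transform of $\varphi$,
evaluated at $\nabla\varphi\in Q$. It is bounded by Lemma \ref{glue}(1). This has
two consequences.

First, $\ip p{\gamma(p)}$ is bounded on $Z$. Outside a compact set, the gradient
of $|p|=\ip pp^{1/2}$ along $Z$ has squared norm $1+\ip p\gamma^2/|p|^2$, which
therefore tends to $1$. Hence $d_Z(z,p_j)\ge(1-o(1))j$ uniformly, and Lemma
\ref{glue}(3) gives
\[
|d\nu_{z,j}(v)|\le\frac{1+o(1)}{1+\delta}\cdot\frac{|dp_j(v)|}{j}.
\]

Second, every limit point $y\in Q$ of the sequence $\nabla\varphi(j\xi_j(x))$
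satisfies $y\cdot\xi(x)=h_Q(\xi(x))$. So the nonnegative function
$h_Q\circ\xi-y\cdot\xi$ vanishes at $x$. If $N$ is differentiable at $x$, it
follows that $y\cdot d\xi=d(h_Q\circ\xi)$ there. Thus, almost everywhere,
\[
\frac{|dp_j(v)|^2}{j^2}=|d\xi_j(v)|^2-\bigl(\nabla\varphi(j\xi_j)\cdot d\xi_j(v)\bigr)^2
\longrightarrow|dN(v)|^2 .
\]
The theorem follows.
\end{proof}

\section{Scalar curvature estimates}\label{scalar}

Write $\Scal_-=\max(-\Scal,0)$. The aim of this section is the following
estimate.

\begin{theorem}\label{core}
Let $X$ be a Riemannian $n$-ball, let $Z$ be a convex graph, and let
$p:\partial X\to Z$ be smooth. Let $E\subset Z\setminus p(\partial X)$ be
compact. Suppose that for every $z\in E$ the visual map $\nu_z$ has degree
$\pm1$ and satisfies $\|d\nu_z\|_1<H$. Then
\[
\Vol\gamma(E)\le\int_X\Bigl(\frac{\Scal_-}{n(n-1)}\Bigr)^{n/2}.
\]
\end{theorem}

We construct a map $f:X\to Z$ which essentially minimizes $\int\|df\|_1$. It is
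only of bounded variation, so degree theory does not apply to it. Instead, a
Dirac operator will show that almost every $z\in E$ has a preimage at which the
Jacobian of $\gamma\circ f$ is at most the integrand above. For endomorphisms
we write $U:T=\tr(UT)$, and we use the global coordinates of $Z$ to take weak
limits.

\subsection*{The map}
Fix $o\in Z$ and let $\Phi=d(o,\cdot)^2/2$, so that $\nabla^2\Phi\ge1$. Fix
$\epsilon>0$ such that
\begin{equation}\label{eps}
\epsilon|\nabla\Phi(z)|\le H-\|d\nu_z\|_1\quad\text{on $\partial X$, for all }z\in E.
\end{equation}
For $x\in\partial X$ let $b_x=b(d(p(x),\cdot))$. Here $b$ is smooth, convex,
nondecreasing and constant near $0$, and $b(r)=r$ for
$r\ge\frac12\dist(E,p(\partial X))$. Each $b_x$ is a smooth convex function on
$Z$, and $\nabla b_x(z)=-\nu_z(x)$ for $z\in E$.

For $0\le\sigma\le1$ and bounded $H^1$ maps $f:X\to Z$, put
\[
\mathcal E_\sigma(f)=\int_X\Bigl(\tr(\sigma^2+df^*df)^{1/2}+\frac\sigma2|df|^2
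+\epsilon\Phi(f)\Bigr)+\int_{\partial X}b_x(f).
\]
The integrand is convex in $df$. Let $B$ be a closed ball containing $o$ and
$p(\partial X)$. Nearest point projection to $B$ is $1$-Lipschitz, so it does not
increase $\mathcal E_\sigma$. For $\sigma>0$ the direct method therefore gives a
minimizer $f_\sigma$ with values in $B$. Set
\[
R_\sigma=df_\sigma(\sigma^2+df_\sigma^*df_\sigma)^{-1/2},\qquad
T_\sigma=df_\sigma R_\sigma^* .
\]
Then $R_\sigma$ has operator norm at most $1$, and $T_\sigma$ is symmetric and
nonnegative, with
\begin{equation}\label{Tlower}
T_\sigma\ge(df_\sigma df_\sigma^*)^{1/2}-\sigma .
\end{equation}
For every bounded $H^1$ vector field $Y$ along $f_\sigma$, the first variation
gives
\begin{equation}\label{EL}
\int_X\ip{R_\sigma+\sigma df_\sigma}{\nabla Y}+\epsilon\int_X\ip{\nabla\Phi}Y
+\int_{\partial X}\ip{\nabla b_x}Y=0.
\end{equation}
Comparison with fixed maps shows that
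$\limsup_{\sigma\to0}\mathcal E_\sigma(f_\sigma)\le\inf\mathcal E_0$. On the other
hand, $\mathcal E_\sigma(f_\sigma)\ge\inf\mathcal E_0+\frac\sigma2\int|df_\sigma|^2$.
Hence
\begin{equation}\label{visc}
\sigma\int_X|df_\sigma|^2\to0 .
\end{equation}

The maps $f_\sigma$ are bounded in $W^{1,1}$. We fix a sequence $\sigma\to0$
along which $f_\sigma\to f\in BV$ almost everywhere, $R_\sigma\to R$ weak-$*$ in
$L^\infty$, and the measures $(\mathrm{id},f_\sigma)_*(T_\sigma\,dx)$ converge
weakly to a measure $\mathbf T$ on $X\times B$. The values of $\mathbf T$ are
nonnegative symmetric tensors.

We use two standard facts about $BV$ maps \cite[Chapter 6]{EG}. At almost every
point, $f$ has a differential $A$ in the $L^1$ sense. Moreover, outside a set of
arbitrarily small measure, $f$ and $A$ agree with a $C^1$ map and its
differential. The next lemma is in the spirit of Anzellotti's pairing
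\cite{Anz}.

\begin{lemma}\label{limit}
Put $T=(AA^*)^{1/2}$. Then $AR^*=T$ almost everywhere. Moreover, for every
continuous nonnegative symmetric tensor $U(x,\zeta)$ on $X\times B$,
\[
\lim_{\sigma\to0}\int_XU(x,f_\sigma):T_\sigma\ \ge\ \int_XU(x,f):T.
\]
\end{lemma}

\begin{proof}
Write $\mathbf T=\mathbf T_x\,dx+\mathbf T^s$, where $\mathbf T_x$ is a measure on
$B$, and $\mathbf T^s\ge0$ lies over a null set of $X$. Let $\phi$ be a test
function in the interior of $X$, and let $Y$ be a smooth vector field on $Z$.
Inserting $\phi\,Y(f_\sigma)$ in \eqref{EL} and using \eqref{visc}, we get
\[
\int\phi\,\nabla Y:d\mathbf T=-\int_X\ip{R\nabla\phi}{Y(f)}
-\epsilon\int_X\phi\,\ip{\nabla\Phi}{Y}(f).
\]
Almost every $x_0$ is a point of $L^1$-differentiability of $f$, a Lebesgue
point of $R$, and a point where the averages of $\mathbf T$ over small balls
converge weakly to $\mathbf T_{x_0}$. Fix such a point, put $\zeta_0=f(x_0)$, and
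suppose that $Y(\zeta_0)=0$. In normal coordinates at $x_0$, take
$\phi=r^{-n}\phi_1(x/r)$, where $\phi_1$ is radial and $\int\phi_1=1$. Letting
$r\to0$ gives
\[
\int_B\nabla Y:d\mathbf T_{x_0}
=-\int_{\RR^n}\ip{R\nabla\phi_1}{\nabla Y(\zeta_0)Ax}\,dx
=\nabla Y(\zeta_0):AR^*,
\]
with $A$ and $R$ evaluated at $x_0$.

Take first $Y=\nabla d(\zeta_0,\cdot)^4$. Then $\nabla Y$ vanishes at $\zeta_0$
and is positive definite elsewhere, so $\mathbf T_{x_0}$ is supported at
$\zeta_0$. General $Y$ now show that its mass is $AR^*$. In particular $AR^*$ is
symmetric and nonnegative.

It remains to show that $AR^*=T$. Since $(AR^*)^2=AR^*RA^*\le AA^*$, we have
$AR^*\le T$. Each map $\log_z$ is $1$-Lipschitz, so \eqref{Tlower} gives
$\|d(\log_zf_\sigma)\|_1\le\tr T_\sigma+n\sigma$. By lower semicontinuity of
total variation, $\|d\log_z\circ A\|_1\le\tr AR^*$ almost everywhere, for all $z$
in a countable dense set. Letting $z\to f(x)$, we get $\tr T\le\tr AR^*$. Hence
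$AR^*=T$.
\end{proof}

\subsection*{The Dirac operator}
Fix $z\in E$ and write $\nu=\nu_z$. Trivialize $TX$ by an orthonormal frame. By
Hopf's degree theorem, we can identify $T_zZ$ isometrically with $\RR^n$ so that
$\nu$ is homotopic to the outer normal $\nn$, read in this frame.

\begin{lemma}\label{dirac}
Let $V:X\to\RR^n$ be a bounded $H^1$ map. There is a function $u\ge0$ with
$\int_X u^2=1$ such that
\begin{multline}\label{D1}
\int_X\Bigl(|\nabla u|^2+|V|^2u^2+\frac{\Scal}4u^2\Bigr)\\
+\int_{\partial X}\Bigl(\ip V\nu+\frac{H-\|d\nu\|_1}2\Bigr)u^2
\le\int_X\|dV\|_1u^2,
\end{multline}
and, for every $a\in\RR^n$,
\begin{equation}\label{D2}
2\int_X\ip aVu^2=-\int_{\partial X}\ip a\nu u^2.
\end{equation}
Moreover $\|u\|_{W^{1,2n}}$ is bounded in terms of $X$, $\nu$ and $\sup|V|$.
\end{lemma}

\begin{proof}
On the trivial bundle with fiber $\Lambda^*\RR^n$, put
$c(e)=e\wedge{}-\iota_e$ for $e\in TX$, and $\bar c(v)=v\wedge{}+\iota_v$ for
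$v\in\RR^n$. These anticommute. The first is skew with square $-|e|^2$, and the
second is symmetric with square $|v|^2$. Let $\nabla$ be the spin connection of
$X$, acting through $c$, and let $D=\sum c(e_i)\nabla_{e_i}$. Then $\bar c(v)$ is
parallel for constant $v$, and $D^2=\nabla^*\nabla+\Scal/4$.

Put $\omega(e,v)=\bar c(v)c(e)$, a symmetric operator of norm $|e||v|$. For a
linear map $S$ put $\omega(S)=\sum\omega(e_i,Se_i)$. By the singular value
decomposition, this has norm at most $\|S\|_1$. We impose the boundary condition
\[
\chi\psi=\psi,\qquad\chi=\omega(\nn,\nu).
\]
The involution $\chi$ preserves parity, and it anticommutes with $c(\nn)c(e)$ for
$e$ tangent to $\partial X$. So the condition is elliptic for every $\nu$
\cite{BB}. When $\nu=\nn$ it is the absolute boundary condition, and $D$ has the
symbol of $d+d^*$. By homotopy invariance, the index of $D+\bar c(V)$ from even
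to odd forms is thus the Euler characteristic of $X$, which is $1$.

Choose $\psi$ satisfying the boundary condition, with $D\psi=-\bar c(V)\psi$ and
$\|\psi\|_2=1$, and put $u=|\psi|$. The last assertion of the lemma follows from
the elliptic $L^q$ estimates.

Let $\mathcal B=\sum c(\nn)c(e_i)\nabla_{e_i}$, the sum being over an orthonormal
basis of $T\partial X$. On the boundary,
\[
\mathcal B\chi+\chi\mathcal B=\sum c(\nn)c(e_i)\nabla_{e_i}\chi=\omega(d\nu)-H\chi,
\]
so $-2\ip{\mathcal B\psi}\psi\ge(H-\|d\nu\|_1)u^2$. The integrated Lichnerowicz
formula now gives
\begin{equation}\label{lich}
\int_X|V|^2u^2=\int_X|D\psi|^2\ge\int_X\Bigl(|\nabla\psi|^2+\frac{\Scal}4u^2\Bigr)
+\int_{\partial X}\frac{H-\|d\nu\|_1}2u^2 .
\end{equation}

For an $H^1$ map $Y:X\to\RR^n$, the one-form $\ip{\omega(\cdot,Y)\psi}\psi$ has
divergence $\ip{\omega(dY)\psi}\psi-2\ip YVu^2$. Its value on $\nn$ is
$\ip Y\nu u^2$, because $\omega(\nn,v)$ anticommutes with $\chi$ when
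$v\perp\nu$. Hence
\[
2\int_X\ip YVu^2+\int_{\partial X}\ip Y\nu u^2=\int_X\ip{\omega(dY)\psi}\psi .
\]
The choice $Y=a$ gives \eqref{D2}. The choice $Y=V$, together with \eqref{lich}
and $|\nabla u|\le|\nabla\psi|$, gives \eqref{D1}.
\end{proof}

On $Z$, define
\[
r=d(z,\cdot),\quad\Xi=\nabla(r^2/2),\quad L=d\log_z,\quad
U=\nabla\Xi-\tfrac12(1+L^*L).
\]
In a Hadamard manifold $\nabla\Xi\ge1\ge L^*L$, so $U\ge0$. For $v\in T_zZ$, let
$K_v$ be the quadratic form $K_v(e,e)=-\sec(e,v)\,|e\wedge v|^2$. At $\exp_zv$, in
a parallel frame, the Jacobi equation gives $\nabla\Xi=1+K_v/3+O(|v|^3)$ and
$L=1-K_v/6+O(|v|^3)$. Therefore
\begin{equation}\label{Uexp}
U(\exp_zv)=\tfrac12K_v+O(|v|^3).
\end{equation}

\begin{lemma}\label{key}
For every $t\geq1$ there is $u_t\in H^1(X)$ with $\int_X u_t^2=1$ and
\begin{equation}\label{keyineq}
\int_X|\nabla u_t+t\,u_tR^*\Xi|^2+t\int_X(U:T)\,u_t^2+\epsilon t\int_Xr^2u_t^2
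\le\frac14\int_X\Scal_-\,u_t^2 .
\end{equation}
Here $r$, $\Xi$ and $U$ are evaluated at $f(x)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{dirac} to $V=t\log_zf_\sigma$. With $t$ fixed, the resulting
functions $u$ are bounded in $W^{1,2n}$ as $\sigma\to0$. For the moment evaluate
everything at $f_\sigma$. With $S=(df_\sigma df_\sigma^*)^{1/2}$, the
Cauchy--Schwarz inequality for the product $LS^{1/2}\cdot S^{1/2}$ and
\eqref{Tlower} give
\begin{equation}\label{dV}
\|dV\|_1=t\|LS\|_1\le\frac t2(1+L^*L):S\le\frac t2(1+L^*L):T_\sigma+nt\sigma .
\end{equation}

Next insert $Y=tu^2\,\Xi$ in \eqref{EL}. The term containing $\sigma df_\sigma$
tends to $0$ by \eqref{visc}. Put $a=\nabla\Phi(z)$. Convexity along the geodesic
from $z$ to $f_\sigma(x)$ gives
\[
t\ip{\nabla\Phi}\Xi\ge\ip aV+tr^2,\qquad t\ip{\nabla b_x}\Xi\ge-\ip\nu V .
\]
Using \eqref{D2}, we obtain
\begin{multline*}
\int_X\Bigl(t(\nabla\Xi:T_\sigma)u^2+2tu\ip{\nabla u}{R_\sigma^*\Xi}
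+\epsilon tr^2u^2\Bigr)\\
\le\int_{\partial X}\Bigl(\ip V\nu+\frac\epsilon2\ip a\nu\Bigr)u^2+o(1).
\end{multline*}
Add this to \eqref{D1}, and use \eqref{dV}. The terms $\ip V\nu$ cancel, and the
remaining boundary terms may be dropped by \eqref{eps}. Since
$|V|\ge t|R_\sigma^*\Xi|$, the result is \eqref{keyineq} for
$f_\sigma,R_\sigma,T_\sigma$, up to an error $o(1)$.

Along a subsequence, $u$ converges uniformly and weakly in $H^1$ to a function
$u_t$. The first integral is weakly lower semicontinuous, and Lemma \ref{limit}
applies to the second. The other two converge.
\end{proof}

\subsection*{Localization}
We now let $t\to\infty$.

\begin{proof}[Proof of Theorem \ref{core}]
Choose compact sets $X_1\subset X_2\subset\cdots$ in the interior of $X$, with
$\Vol(X\setminus X_l)\to0$, such that on $X_l$ the maps $f$ and $A$ agree with a
$C^1$ map $f_l$ and its differential. We may assume that every point of $X_l$ is
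a point of $L^1$-differentiability of $f$, and a Lebesgue point of $R$ and $T$,
at which $AR^*=T$.

Let $\vartheta_l(z)$ be the upper density at $z$ of the image under $f$ of the
volume of $X\setminus X_l$. It decreases with $l$, and
$\int_Z\vartheta_l\le\Vol(X\setminus X_l)$. So for almost every $z$ we have
$\vartheta_l(z)\to0$, and $z$ is a regular value of every $f_l$. Fix such a point
$z\in E$.

Its preimages $x_1,x_2,\dots$ in $\bigcup X_l$ have invertible differentials
$A_i$, and each $X_l$ contains finitely many of them. There are constants $C_l$
such that, for small $s$, the set $\{r\le s\}\cap X_l$ is covered by the balls
$B(x_i,C_ls)$ with $x_i\in X_l$.

\emph{The functions $u_t$ concentrate at the points $x_i$.} By \eqref{keyineq},
$\int r^2u_t^2\le C/t$, and hence $\|u_t\|_{H^1}^2\le Ct$. So for $\kappa>0$, the
integral of $u_t^2$ over $\{r>\kappa/\sqrt t\}$ is at most $C/\kappa^2$. By the
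H\"older and Sobolev inequalities, its integral over
$\{r\le\kappa/\sqrt t\}\setminus X_l$ is at most
\[
Ct\,\Vol\bigl(\{r\le\kappa/\sqrt t\}\setminus X_l\bigr)^{2/n}
\le C\kappa^2\vartheta_l(z)^{2/n}+o(1).
\]
Both bounds are small if we take first $\kappa$ and then $l$ large. The rest of
the integral comes from finitely many balls $B(x_i,C_l\kappa/\sqrt t)$.

The rescaled functions $t^{-n/4}u_t(\exp_{x_i}(y/\sqrt t))$ are bounded in $H^1$
on every ball. Along a subsequence, they converge for every $i$, in
$L^2_{\mathrm{loc}}$ and almost everywhere, to functions $g_i(y)$. Put
$m_i=\int g_i^2$. We have shown that
\begin{equation}\label{mass}
\sum_im_i=1,\qquad\int_X\Scal_-\,u_t^2\to\sum_im_i\Scal_-(x_i).
\end{equation}

\emph{The limits are Gaussian.} Rescale at $x_i$ in the same way. Along a further
subsequence, almost everywhere, $\sqrt t\log_zf$ and $\sqrt t\,\Xi$ tend to
$A_iy$, while $R$ and $T$ tend to their values at $x_i$. The rescaled fields
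$\sqrt t\,u_tR^*\Xi$ are bounded in $L^2$, so they converge weakly to their
pointwise limit. The first term of \eqref{keyineq} acquires a factor $1/t$ under
rescaling. Hence
\[
\nabla g_i+(S_iy)\,g_i=0,\qquad S_i=R(x_i)^*A_i=(A_i^*A_i)^{1/2},
\]
where the last equality follows from Lemma \ref{limit}. Thus $g_i^2$ is a
multiple of $e^{-\ip{S_iy}y}$.

With respect to this Gaussian, $v=A_iy$ has covariance
$\frac12A_iS_i^{-1}A_i^*=\frac12T(x_i)$. Let $e_a$ and $\lambda_a$ be the
eigenvectors and eigenvalues of $T=T(x_i)$. By \eqref{gausseq} and Maclaurin's
inequality, the mean of $\frac12K_v:T$ is
\begin{align*}
\frac14\sum_{a\ne b}\lambda_a\lambda_b\,|\sec(e_a,e_b)|
&=\frac12\,\sigma_2\bigl(T^{1/2}\,\II\,T^{1/2}\bigr)\\
&\ge\frac{n(n-1)}4\bigl(|\det A_i|\det\II(z)\bigr)^{2/n}.
\end{align*}

Apply Fatou's lemma to the second term of \eqref{keyineq}, using \eqref{Uexp}. By
\eqref{mass},
\[
n(n-1)\sum_im_i\bigl(|\det A_i|\det\II(z)\bigr)^{2/n}\le\sum_im_i\Scal_-(x_i).
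\]
So at least one of the points $x_i$ lies in the set
\[
X'=\Bigl\{x\in\bigcup X_l:\ |\det A|\,\det\II(f(x))
\le\Bigl(\frac{\Scal_-(x)}{n(n-1)}\Bigr)^{n/2}\Bigr\}.
\]
Thus $f(X')$ contains almost all of $E$. By the area formula, applied to $\gamma$
and to the maps $f_l$,
\[
\Vol\gamma(E)\le\int_E\det\II\le\int_{X'}|\det A|\,\det\II(f)
\le\int_X\Bigl(\frac{\Scal_-}{n(n-1)}\Bigr)^{n/2}.\qedhere
\]
\end{proof}

It remains to absorb the boundary error $w$ by a conformal change.

\begin{proof}[Proof of Theorem \ref{master}]
Take $Z$ and $E$ from Lemma \ref{glue}; we may assume that $E\neq\emptyset$. Take
$p_j$ from Theorem \ref{visualthm}. The continuous functions
$(\sup_{z\in E}\|d\nu_{z,j}\|_1-H)_+$ are almost everywhere at most $w+w_j$, where
$w_j\to0$ boundedly almost everywhere. So for some large $j$ there is a smooth
function $\tilde w>0$ with $[\tilde w]<\eta$ and
\[
\|d\nu_{z,j}\|_1<H+\tilde w\qquad(z\in E).
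\]

Put $a=4(n-1)/(n-2)$, and let $u>0$ be the first eigenfunction of the Robin
problem
\[
-a\Delta u=\lambda u,\qquad a\,\partial_\nn u=2\tilde wu .
\]
Since $a>2\eta$, the definition of $[\tilde w]$ gives $\lambda\ge-2\eta$. Multiply
the metric of $X$ by $u^{4/(n-2)}$. The new mean curvature is
$u^{-2/(n-2)}(H+\tilde w)$, and $\|d\nu_{z,j}\|_1$ is multiplied by
$u^{-2/(n-2)}$. So Theorem \ref{core} applies to the new metric.

The new scalar curvature is $u^{-4/(n-2)}(\Scal+\lambda)$, and the volume element
is multiplied by $u^{2n/(n-2)}$. Therefore
\[
\Vol Q-C_n\Lambda_Q(\delta)\le\Vol\gamma(E)
\le\Bigl(1+\frac{2\eta}{n(n-1)}\Bigr)^{n/2}\Vol X.\qedhere
\]
\end{proof}

\end{document}
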